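\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{Ques}[Thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Sobolev extension from Gromov hyperbolic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gromov hyperbolic domain, John domain, inner uniform domain, Sobolev extension domain}

\begin{abstract}
We determine which bounded Gromov hyperbolic domains in $\IR^n$ are $W^{m,p}$-extension domains, for all $n\ge2$, $m\ge1$ and $1<p<\infty$. For $p\le n$, they are the John domains that come close to touching themselves only on a set of codimension greater than $mp$, in a scale-invariant sense. For $p>n$, they are the domains satisfying a subhyperbolic curve condition that does not involve $m$. The result applies to every bounded quasiconformal image of a uniform domain, in particular to bounded quasiconformal balls and to bounded finitely connected planar domains. It carries the planar theorems of Jones, Shvartsman--Zobin and Koskela--Rajala--Zhang over to all dimensions. As a consequence, in this class the extension property is open in $p$, passes to lower orders of smoothness, and is bi-Lipschitz invariant.
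\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

In the plane, the Riemann mapping theorem turns many analytic questions about a simply connected domain into questions about its shape. In higher dimensions topology has no such force. Bonk, Heinonen and Koskela \cite{BHK} showed that a good substitute for simple connectivity is the Gromov hyperbolicity of the quasihyperbolic metric. In this paper we solve, for their class of domains, a problem that has been tied to uniform domains since the work of Jones \cite{Jo}: to decide from the geometry of a domain whether its Sobolev functions extend to the whole space.

We begin with the classes of domains involved. Throughout, $D\subset\IR^n$, $n\ge2$, is a bounded domain and $d(x)=\dist(x,\partial D)$. The \emph{inner distance} $\sigma(x,y)$ is the infimum of the lengths $\ell(\gamma)$ of the curves $\gamma\subset D$ joining $x$ and $y$.

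\begin{defn}
The domain $D$ is \emph{$c$-John} with center $o\in D$, $c\ge1$, if every $x\in D$ is joined to $o$ by a curve $\gamma\subset D$ with $\ell(\gamma[x,z])\le c\,d(z)$ for all $z\in\gamma$. It is \emph{$b$-inner uniform}, $b\ge1$, if any $x,y\in D$ are joined by a curve $\gamma\subset D$ such that
\begin{enumerate}
\item $\min\{\ell(\gamma[x,z]),\ell(\gamma[z,y])\}\le b\,d(z)$ for all $z\in\gamma$, and
\item $\ell(\gamma)\le b\,\sigma(x,y)$.
\end{enumerate}
It is \emph{quasiconvex} if $\sigma(x,y)\le C|x-y|$ for all $x,y\in D$, and \emph{uniform} if it is both inner uniform and quasiconvex.
\end{defn}

\begin{defn}
The \emph{quasihyperbolic metric} $k$ of $D$ is the length metric with element $|dz|/d(z)$. The domain is \emph{Gromov hyperbolic} if there is $\delta$ such that, in every geodesic triangle of $(D,k)$, each side is within distance $\delta$ of the union of the other two.
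\end{defn}

Quasiconformal images of uniform domains are Gromov hyperbolic \cite{BHK}. This includes quasiconformal balls in $\IR^n$ and finitely connected domains in the plane. The notions above are related as follows.

\begin{Thm}[{\cite[Theorem 1.11 and Proposition 7.12]{BHK}}]\label{thm:A}
A bounded domain in $\IR^n$ is inner uniform if and only if it is a Gromov hyperbolic John domain.
\end{Thm}

Guo, Huang, Li and Wang \cite{GHLW} took up the question of how the constants in Theorem \ref{thm:A} depend on $n$, and their paper was our starting point. We ask instead what the step from inner uniformity to uniformity means for analysis on the domain. Our constants may depend on $n$, and no dimension-free statement is used.

We call $D$ a \emph{$W^{m,p}$-extension domain} if every function in $W^{m,p}(D)$ is the restriction of a function in $W^{m,p}(\IR^n)$. For $1<p<\infty$ this is equivalent to the existence of a bounded linear extension operator \cite{HKT}. Jones \cite{Jo} proved that uniform domains are extension domains for all $m$ and $p$. For a single pair $(m,p)$, however, uniformity is usually not necessary. The sharp conditions known in the plane involve the following notion.

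\begin{defn}
Let $0<\alpha<1$. The domain $D$ is \emph{$\alpha$-subhyperbolic} if there is $C$ such that any $x,y\in D$ are joined by a curve $\gamma\subset D$ with
\[
\int_\gamma d(z)^{\alpha-1}\,|dz|\le C|x-y|^\alpha .
\]
\end{defn}

\begin{Thm}\label{thm:B}
Let $D\subset\IR^2$ be bounded and simply connected.
\begin{enumerate}
\item \textup{(\cite{GLV,Jo})} $D$ is a $W^{1,2}$-extension domain if and only if it is uniform.
\item \textup{(\cite{BK2,Sh2} for $m=1$, \cite{SZ} in general)} For $2<p<\infty$, $D$ is a $W^{m,p}$-extension domain if and only if it is $\frac{p-2}{p-1}$-subhyperbolic.
\item \textup{(\cite{KRZ})} For $1<p<2$, $D$ is a $W^{1,p}$-extension domain if and only if there is $C$ such that any $x,y\in\IR^2\setminus D$ are joined by a curve $\gamma\subset\IR^2\setminus D$ with $\int_\gamma\dist(z,\partial D)^{1-p}\,|dz|\le C|x-y|^{2-p}$.
\end{enumerate}
\end{Thm}

For $m=1$, parts (1) and (2) have known analogues for quasiconformal images of uniform domains in $\IR^n$; see \cite{HK} for $p=n$ and \cite{BK2,Sh2} for $p>n$. The proofs in \cite{SZ}, and in \cite{KRZ}, rely on the topology of the plane. For $p<n$ and $n\ge3$ there are necessary conditions. Buckley and Koskela \cite{BK1} derived the John condition from a separation property. Garc\'ia-Bravo, Rajala and Takanen bounded the dimension of the set of two-sided boundary points \cite{GRT1} and generalized the necessity in part (3) \cite{GRT2}. They also constructed an extension domain that is homeomorphic to a ball and has $n$-dimensional boundary, so a purely topological hypothesis is too weak. To our knowledge, no geometric characterization was available for $1<p<n$, even for quasiconformal balls in $\IR^3$ with $m=1$, or for simply connected planar domains with $m\ge2$.

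\begin{Ques}\label{ques}
Which Gromov hyperbolic domains in $\IR^n$ are $W^{m,p}$-extension domains?
\end{Ques}

\subsection{Main results}

Our answer uses one number, which measures how much a domain comes close to touching itself. For $z\in\IR^n$ and $r>0$, let
\[
\Delta(z,r)=\diam_\sigma\bigl(D\cap B(z,r)\bigr)
\]
be the inner diameter of the part of $D$ in the open ball $B(z,r)$. We put $\Delta(z,r)=0$ if this part is empty.

\begin{defn}\label{def:kappa}
For $0<r<s$, the \emph{contact set} of $D$ is the open set
\[
Z(r,s)=\{z\in\IR^n:\ \Delta(z,r)>s\}.
\]
The \emph{contact codimension} $\kappa(D)$ is the supremum of the $q\ge0$ for which there is $C$ such that
\begin{equation}\label{eq:kappa}
|Z(r,s)\cap B(x,s)|\le C\Bigl(\frac rs\Bigr)^q s^n
\qquad\text{for all }x\in\IR^n\text{ and }0<r<s .
\end{equation}
\end{defn}

Thus $Z(r,s)$ consists of the points that lie within distance $r$ of two points of $D$ whose inner distance exceeds $s$. We will see that $\kappa(D)=\infty$ if $D$ is quasiconvex, and $\kappa(D)\le n$ otherwise. The following theorem answers Question \ref{ques} for bounded domains and $1<p<\infty$.

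\begin{thm}\label{thm:main}
Let $D\subset\IR^n$ be a bounded Gromov hyperbolic domain, let $m\ge1$ be an integer, and let $1<p<\infty$.
\begin{enumerate}
\item If $p\le n$, then $D$ is a $W^{m,p}$-extension domain if and only if it is a John domain and $\kappa(D)>mp$.
\item If $p>n$, then $D$ is a $W^{m,p}$-extension domain if and only if it is $\frac{p-n}{p-1}$-subhyperbolic.
\end{enumerate}
\end{thm}

The sufficiency in part (2) is due to Shvartsman \cite{Sh2}; the other three implications are proved here. The theorem determines the full range of admissible exponents.

\begin{cor}\label{cor:range}
Let $D\subset\IR^n$ be a bounded Gromov hyperbolic domain, and let $I_m$ be the set of $p\in(1,\infty)$ for which $D$ is a $W^{m,p}$-extension domain.
\begin{enumerate}
\item If $D$ is uniform, then $I_m=(1,\infty)$.
\item If $D$ is John but not uniform, then $\kappa(D)\le n$ and $I_m=\{p:1<p<\kappa(D)/m\}$.
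\item If $D$ is not John, then $I_m=(p_0,\infty)$ for some $p_0\in[n,\infty]$ that does not depend on $m$.
\end{enumerate}
In particular, $I_m$ is open and $I_{m+1}\subset I_m$. If $1<p\le n\le mp$, then $p\in I_m$ if and only if $D$ is uniform.
\end{cor}

The last statement is a converse to the theorem of Jones. The next corollary is known for arbitrary domains when $m=1$ \cite{HKT}. For $m\ge2$ it cannot be obtained by a change of variables, because bi-Lipschitz maps do not preserve $W^{m,p}$.

\begin{cor}\label{cor:bilip}
Let $1<p<\infty$, and let $f:D\to D'$ be a homeomorphism between bounded domains in $\IR^n$ that is bi-Lipschitz in the Euclidean metric. If $D$ is a Gromov hyperbolic $W^{m,p}$-extension domain, then so is $D'$.
\end{cor}

Every value $\kappa(D)\in[1,n]$ occurs in Corollary \ref{cor:range}(2), and both implications of Theorem \ref{thm:main}(1) fail without hyperbolicity; see Section \ref{subsec:examples}. We do not treat the endpoints $p=1$ and $p=\infty$, or unbounded domains.

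\subsection{Short comments on the proof}

The central object is the \emph{gap function}
\begin{equation}\label{eq:gap}
g_s(z)=\min\bigl\{s,\ \inf\{r>0:\Delta(z,r)>s\}\bigr\},\qquad z\in\IR^n,\ s>0,
\end{equation}
where $\inf\emptyset=\infty$. In a John domain, each of two nearly touching pieces contains a ball of the size of the gap between them. Hence $g_s^{-m}$ is dominated by the maximal function of the $m$-th derivatives of any function that separates the two pieces. For an extension domain this gives a scale-invariant bound for $\int g_s^{-mp}$. Since $g_s$ increases with $s$, the bound says that $g_s^{-mp}$ is an $A_1$ weight, and so it improves to a larger exponent. This is the mechanism known from Aikawa's condition for powers of the distance to a fixed set \cite{Ai,KZ}. Here it is applied to a family of functions whose small values mark different sets at different scales.

For the converse we estimate a sharp maximal function along inner uniform curves. The gain in the exponent lets us sum over the scales between the gap and the inner distance. The corkscrew balls of the John domain let us sum over the scales at which contact occurs.

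The remaining necessity statements use sums of polynomials that are cut off at separating balls. For $m=1$ this method goes back to \cite{BK1,BK2}, and test functions with polynomial pieces appear in \cite{SZ}. We allow the separating balls to overlap and control the overlap by Bojarski's duality argument \cite{Bo}. No planar topology is then needed.

\medskip
\noindent{\bf Structure.} Section \ref{sec:2} contains the quoted results and the basic properties of the gap function. In Section \ref{sec:3} we prove the extension theorem for inner uniform domains. In Section \ref{sec:4} we establish the necessary conditions, complete the proofs, and give examples.

\medskip
\noindent{\bf Notation.} The letter $C$ denotes positive constants that may depend on $D$, $n$, $m$, $p$ and other fixed exponents, but not on points, radii or functions. For a ball $B$, we write $\lambda B$ for its concentric dilate and $\avg_B f=|B|^{-1}\int_Bf$. The centered Hardy--Littlewood maximal operator is $M$, and $\mathcal P$ is the space of polynomials of degree at most $m-1$.

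\section{Preliminaries and auxiliary results}\label{sec:2}

\subsection{List of coefficients}
\begin{enumerate}
\item $c$ and $b$ are the John and inner uniformity constants of $D$, when these exist;
\item $L=\diam_\sigma D$;
\item $\Lambda\ge1$ is the constant in Theorem \ref{thm:sep};
\item $a=1/(2c)$, and $A\ge1$ is the constant in Lemma \ref{lem:john}.
\end{enumerate}
We also fix a smooth function $\chi$ with compact support in $B(0,3)$ such that $\chi=1$ on $B(0,2)$.

\subsection{Quasihyperbolic geodesics and Gromov hyperbolic domains}\label{subsec:geod}

Any two points of $D$ are joined by a quasihyperbolic geodesic, and $|\log d(x)-\log d(y)|\le k(x,y)$; see \cite{GO}. Let $\gamma$ be a geodesic from $x$ to $y$. The \emph{marks} of $\gamma$ are the points $z_j\in\gamma$ with $k(x,z_j)=j$, where $j$ is an integer and $0\le j\le k(x,y)$. We write
\[
r_j=d(z_j),\qquad Q_j=B(z_j,r_j/4).
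\]
Every point of $Q_j$ is within quasihyperbolic distance $\log\frac43<\frac12$ of $z_j$, so the balls $Q_j$ are pairwise disjoint. Moreover, $d\le er_j$ on the part of $\gamma$ between $z_j$ and the next mark, or between $z_j$ and $y$ if $z_j$ is the last mark. Hence, for $0<\alpha\le1$,
\begin{equation}\label{eq:marks}
\int_\gamma d(z)^{\alpha-1}\,|dz|\le e\sum_jr_j^\alpha,
\qquad
\ell(\gamma[x,z_i])\le e\sum_{j<i}r_j .
\end{equation}

Hyperbolicity enters only through Theorem \ref{thm:A} and the following result.

\begin{Thm}[{\cite[Section 7]{BHK}; see also \cite[Theorem 1.2]{KLM}}]\label{thm:sep}
Let $D\subset\IR^n$ be a bounded Gromov hyperbolic domain. There is $\Lambda\ge1$ with the following property. If $\gamma$ is a quasihyperbolic geodesic and $\beta\subset D$ is a curve with the same end points, then
\begin{enumerate}
\item \textup{(Gehring--Hayman inequality)} $\ell(\gamma)\le\Lambda\,\ell(\beta)$;
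\item \textup{(ball separation)} for every $z\in\gamma$, the curve $\beta$ meets the closed ball
\[
B_z:=\overline B(z,\Lambda d(z)).
\]
\end{enumerate}
\end{Thm}

By (2), if neither end point of $\gamma$ belongs to $B_z$, then the end points lie in different components of $D\setminus B_z$.

\subsection{John domains}

The following packing argument will be used twice.

\begin{lem}\label{lem:pack}
Let $V\subset D$ be connected with $\diam V\le T$, and let $\lambda\ge1$. Suppose that for every $w\in V$ there is $w^*\in D$ with $\sigma(w,w^*)\le\lambda T$ and $d(w^*)\ge T/\lambda$. Then
\[
\diam_\sigma V\le4\lambda(3\lambda^2)^nT .
\]
\end{lem}

\begin{proof}
Let $N$ be the integer part of $(3\lambda^2)^n$, and suppose that $\sigma(w_0,w)\ge4\lambda NT$ for some $w_0,w\in V$. The function $\sigma(w_0,\cdot)$ is continuous and $V$ is connected, so there are $w_i\in V$ with $\sigma(w_0,w_i)=4\lambda Ti$ for $0\le i\le N$. Every point of $B(w_i^*,T/\lambda)$ is at inner distance less than $2\lambda T$ from $w_i$. These $N+1$ balls are therefore disjoint. They all lie in $B(w_0,3\lambda T)$, which is impossible by comparison of volumes.
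\end{proof}

\begin{lem}\label{lem:john}
Let $D$ be $c$-John and put $a=1/(2c)$. Then $L<\infty$, and the following statements hold.
\begin{enumerate}
\item For $x\in D$ and $0<t\le L$ there is a point $w(x,t)\in D$ with
\[
\sigma(x,w(x,t))\le t,\qquad d(w(x,t))\ge at .
\]
In particular, $B(w(x,t),at)$ is contained in the connected set $\{y\in D:\sigma(x,y)<2t\}$.
\item There is $A\ge1$ such that $\diam_\sigma V\le A\diam V$ for every connected set $V\subset D$.
\item If $x\in\IR^n$ and $0<\rho\le L$, then at most $(3/a)^n$ components of $D\cap B(x,3\rho)$ meet $B(x,\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Every John curve has length at most $c\,d(o)$, so $L\le2c\,d(o)$. If the John curve from $x$ has length at least $t$, let $w(x,t)$ be its point at arc length $t$ from $x$. Otherwise let $w(x,t)=o$. This proves (1). Statement (2) follows from (1) and Lemma \ref{lem:pack} with $T=\diam V\le L$ and $\lambda=1/a$. By (1), each component in (3) contains a ball of radius $a\rho$, and (3) follows by comparison of volumes.
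\end{proof}

\subsection{The gap function}

The function $g_s$ of \eqref{eq:gap} is $1$-Lipschitz, because $B(z,r)\subset B(z',r+|z-z'|)$. It is also immediate that
\begin{equation}\label{eq:gprop}
g_t\le g_s\le s\quad(0<t\le s),\qquad \{g_s<r\}=Z(r,s)\quad(0<r<s).
\end{equation}

\begin{lem}\label{lem:A1}
Let $q>0$. Then $\kappa(D)>q$ if and only if there is $C$ such that
\begin{equation}\label{eq:aikawa}
\avg_{B(x,s)}g_s^{-q}\le Cs^{-q}\qquad\text{for all }x\in\IR^n\text{ and }s>0 .
\end{equation}
\end{lem}

\begin{proof}
If \eqref{eq:kappa} holds with an exponent larger than $q$, then \eqref{eq:aikawa} follows from \eqref{eq:gprop} by summing over the sets $\{2^{-j-1}s\le g_s<2^{-j}s\}$.

Conversely, assume \eqref{eq:aikawa}. We claim that
\begin{equation}\label{eq:A1}
\avg_Bg_s^{-q}\le C\inf_Bg_s^{-q}
\end{equation}
for every ball $B=B(y,t)$, with $C$ independent of $s$. There are three cases.

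If $t\ge s$, cover $B$ by at most $C(t/s)^n$ balls of radius $s$. The average is then at most $Cs^{-q}$, while $g_s\le s$.

If $t<s$ and $g_s(y)\ge2t$, then $g_s(y)/2\le g_s\le3g_s(y)/2$ on $B$.

If $t<s$ and $g_s(y)<2t$, then $g_t\le g_s\le3t$ on $B$. By \eqref{eq:aikawa} at the scale $t$,
\[
\avg_Bg_s^{-q}\le\avg_Bg_t^{-q}\le Ct^{-q}\le C\inf_Bg_s^{-q}.
\]

This proves \eqref{eq:A1}. Thus the functions $g_s^{-q}$ are $A_1$ weights with a common constant. By the reverse H\"older inequality \cite[Chapter V]{St}, \eqref{eq:aikawa} holds with some exponent $q'>q$. Chebyshev's inequality and \eqref{eq:gprop} then give \eqref{eq:kappa} with the exponent $q'$.
\end{proof}

\begin{lem}\label{lem:qc}
If $D$ is quasiconvex, then $\kappa(D)=\infty$. If $\kappa(D)>n$, then $D$ is quasiconvex.
\end{lem}

\begin{proof}
If $D$ is quasiconvex, then $\Delta(z,r)\le Cr$. So $Z(r,s)$ is empty for $r\le s/C$, and \eqref{eq:kappa} holds for every $q$.

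Suppose now that \eqref{eq:kappa} holds with some $q>n$. Let $x,y\in D$ and $t=|x-y|$, and assume that $s:=\sigma(x,y)/2>2t$. Then $B(x,t)\subset Z(2t,s)$, so $t^n\le C(t/s)^qs^n$. Hence $s\le Ct$.
\end{proof}

\subsection{Sobolev spaces}

We use two elementary facts. The first is the Poincar\'e inequality: if $B$ is a ball of radius $r$ and $u\in W^{m,1}(B)$, then there is $P\in\mathcal P$ with
\begin{equation}\label{eq:poinc}
\avg_B|u-P|\le Cr^m\avg_B|\nabla^mu| .
\end{equation}
The second is the equivalence of norms on $\mathcal P$: for every ball $B$ and $\lambda\ge1$,
\begin{equation}\label{eq:poly}
\sup_{\lambda B}|P|\le C(\lambda)\avg_B|P|\qquad(P\in\mathcal P).
\end{equation}

We also need two theorems of Shvartsman. For $u\in L^1(D)$ and $x\in D$, put
\[
u^\#(x)=\sup_{r>0}\ \inf_{P\in\mathcal P}\ \frac1{r^{m+n}}\int_{D\cap B(x,r)}|u-P| .
\]

\begin{Thm}[\cite{Sh1}; see also \cite{HKT}]\label{thm:trace}
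Let $1<p<\infty$, and suppose that $|D\cap B(x,r)|\ge r^n/C$ for all $x\in D$ and all sufficiently small $r$, uniformly in $x$. Then $u\in L^p(D)$ is the restriction of a function in $W^{m,p}(\IR^n)$ if and only if $u^\#\in L^p(D)$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 1.1]{Sh2}}]\label{thm:subhyp}
Let $n<p<\infty$, and let $D$ be $\frac{p-n}{p-1}$-subhyperbolic. Then there is $\tilde p\in(n,p)$ such that $D$ is a $W^{m,q}$-extension domain for all $m\ge1$ and $\tilde p<q<\infty$.
\end{Thm}

\section{Extension from inner uniform domains}\label{sec:3}

In this section we prove the sufficiency in Theorem \ref{thm:main}(1). No upper bound on $p$ is needed.

\begin{thm}\label{thm:suff}
Let $D\subset\IR^n$ be a bounded inner uniform domain, and let $1<p<\infty$. If $\kappa(D)>mp$, then $D$ is a $W^{m,p}$-extension domain.
\end{thm}

\begin{proof}
The domain is John by Theorem \ref{thm:A}, and Lemma \ref{lem:john}(1) gives the density condition of Theorem \ref{thm:trace}. It therefore suffices to prove that
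\begin{equation}\label{eq:goal}
\|u^\#\|_{L^p(D)}\le C\|\nabla^mu\|_{L^p(D)}\qquad(u\in W^{m,p}(D)).
\end{equation}
If $u_j\to u$ in $L^1(D)$, then $u^\#\le\liminf u_j^\#$. By the Meyers--Serrin theorem and Fatou's lemma, we may thus assume that $u$ is smooth in $D$.

Let $h=|\nabla^mu|$ in $D$ and $h=0$ outside $D$. Choose $\varepsilon>0$ with
\[
q:=(m+\varepsilon)p<\kappa(D).
\]
Let $\mathcal T$ be the set of integer powers of $2$ that are at most $L$, and put
\[
h_t(x)=\avg_{B(x,Kt)}h,\qquad K=2+8b .
\]

\medskip
\noindent\emph{Step 1: a chain of balls.}
Fix $x\in D$ and $r$ with $d(x)<r\le L$. Put
\[
s=\max\{r,\Delta(x,r)\}\le L,\qquad w=w(x,s).
\]
Let $y\in D\cap B(x,r)$. Then $\sigma(y,w)\le2s$, so $y$ is joined to $w$ by an inner uniform curve $\gamma$ of length $l\le2bs$. Parametrize $\gamma$ by arc length from $y$, and set $\gamma(\tau)=w$ for $l\le\tau\le2bs$. We have
\begin{equation}\label{eq:carrot}
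d(\gamma(\tau))\ge\eta\tau\quad(0\le\tau\le2bs),\qquad\eta=\frac a{4b^2}.
\end{equation}
Indeed, if $l-\tau\le as/2$, then $d(\gamma(\tau))\ge as/2$ because $d(w)\ge as$. Otherwise $d(\gamma(\tau))\ge\min\{\tau,as/2\}/b$. Both bounds are at least $\eta\tau$.

For $j\ge0$ put
\[
\tau_j=2bs(1-\eta/2)^j,\qquad B_j=B(\gamma(\tau_j),\eta\tau_j).
\]
By \eqref{eq:carrot}, $B_j\subset D\cap B(y,2\tau_j)$. Since $|\gamma(\tau_j)-\gamma(\tau_{j+1})|\le\eta\tau_j/2$, we also have $\frac12B_{j+1}\subset B_j\cap B_{j+1}$. Let $P_j$ be given by \eqref{eq:poinc} for $B_j$. The ball $B_0$ does not depend on $y$, so we may take the same $P_0$ for all $y$.

Apply \eqref{eq:poly} to $P_j-P_{j+1}$ on $\frac12B_{j+1}$, and then \eqref{eq:poinc} on $B_j$ and $B_{j+1}$. This gives
\[
|P_j(y)-P_{j+1}(y)|\le C\tau_j^m\avg_{B(y,2\tau_j)}h .
\]
Since $u$ is smooth near $y$, we have $\avg_{B_j}|P_j-u(y)|\to0$, and so $P_j(y)\to u(y)$ by \eqref{eq:poly}. Therefore
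\[
|u(y)-P_0(y)|\le C\sum_{j\ge0}\tau_j^m\avg_{B(y,2\tau_j)}h .
\]
We integrate over $y$, using Fubini's theorem for the terms with $\tau_j\le r$, and the inclusion $B(y,2\tau_j)\subset B(x,r+2\tau_j)$ for the others. The result is
\begin{equation}\label{eq:chain}
\frac1{r^n}\int_{D\cap B(x,r)}|u-P_0|\le C\sum_{j\ge0}\tau_j^m\avg_{B(x,r+2\tau_j)}h .
\end{equation}

\medskip
\noindent\emph{Step 2: a pointwise estimate.}
To each $j$ assign the largest $t\in\mathcal T$ that is strictly less than $\min\{s,\max\{r,\tau_j\}\}$. Then
\[
r/2\le t<s,\qquad\tau_j\le4bt,\qquad t\le r+2\tau_j\le Kt .
\]
The numbers $\tau_j$ decrease geometrically, so the sum of $\tau_j^m$ over the indices assigned to one $t$ is at most $Ct^m$. Hence the right side of \eqref{eq:chain} is at most
\[
C\sum_{t\in\mathcal T,\ r/2\le t<s}t^mh_t(x).
\]

For every $t$ in this sum we have $d(x)<2t$ and $g_t(x)\le r$. The second inequality is clear if $t<r$. If $t\ge r$, then $s>r$, and so $\Delta(x,r)=s>t$. It follows that
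\[
\Bigl(\frac tr\Bigr)^m\le\Bigl(\frac rt\Bigr)^\varepsilon\Bigl(\frac t{g_t(x)}\Bigr)^{m+\varepsilon}.
\]
The sum of $(r/t)^\varepsilon$ over dyadic $t\ge r/2$ is bounded, so
\[
\frac1{r^{m+n}}\int_{D\cap B(x,r)}|u-P_0|
\le C\sup_{t\in\mathcal T,\ 2t>d(x)}\Bigl(\frac t{g_t(x)}\Bigr)^{m+\varepsilon}h_t(x).
\]

For $r\le d(x)$, the corresponding term in the definition of $u^\#(x)$ is at most $C\,Mh(x)$ by \eqref{eq:poinc}. Radii $r>L$ do not increase the supremum, since $\diam D\le L$. With $D_t=\{x\in D:d(x)<2t\}$, we conclude that
\begin{equation}\label{eq:pointwise}
(u^\#)^p\le C(Mh)^p+C\sum_{t\in\mathcal T}\Bigl(\frac t{g_t}\Bigr)^qh_t^p\,\mathbf 1_{D_t}\qquad\text{in }D .
\end{equation}

\medskip
\noindent\emph{Step 3: summation over the scales.}
Fix $t\in\mathcal T$, and let $\{y_i\}$ be a maximal $t$-separated subset of $D_t$. The balls $B(y_i,t)$ cover $D_t$. Put
\[
W_i=B\bigl(w(y_i,t),at/2\bigr)\subset B(y_i,2t).
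\]
The balls $W_i$ have bounded overlap, and they lie in $\{x\in D:at/2<d(x)<4t\}$. For $x\in B(y_i,t)$ and $y\in W_i$ we have $B(x,Kt)\subset B(y,(K+3)t)$, and hence $h_t(x)\le C\,Mh(y)$. Since $q<\kappa(D)$, Lemma \ref{lem:A1} gives
\[
\int_{D_t}\Bigl(\frac t{g_t}\Bigr)^qh_t^p
\le C\sum_it^n\inf_{W_i}(Mh)^p
\le C\int_{\{x\in D:\ at/2<d(x)<4t\}}(Mh)^p .
\]
As $t$ runs through $\mathcal T$, the sets in the last integral have bounded overlap. Thus \eqref{eq:pointwise} and the maximal theorem yield
\[
\|u^\#\|_{L^p(D)}\le C\|Mh\|_p\le C\|h\|_p ,
\]
which is \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:4}

\subsection{Preparation for the proof}

In Sections 4.1--4.4, $D$ is a bounded $W^{m,p}$-extension domain with $1<p<\infty$. We fix $o\in D$ and put $B^o=B(o,d(o)/2)$. We first remove the lower order terms from the extension estimate.

\begin{lem}\label{lem:hom}
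Every $u\in W^{m,p}(D)$ has an extension $U\in W^{m,p}_{\rm loc}(\IR^n)$ with
\[
\|\nabla^mU\|_{L^p(\IR^n)}\le C\|\nabla^mu\|_{L^p(D)} .
\]
If $u=0$ on $B^o$, then $U$ can be chosen in $W^{m,p}(\IR^n)$.
\end{lem}

\begin{proof}
By the open mapping theorem, every $v\in W^{m,p}(D)$ has an extension whose $W^{m,p}$-norm is at most $C\|v\|_{W^{m,p}(D)}$. By Rellich's theorem, the embedding $W^{m,p}(D)\subset W^{m-1,p}(D)$ is then compact.

Let $\Pi u\in\mathcal P$ be defined by $\int_{B^o}(u-\Pi u)P=0$ for all $P\in\mathcal P$. Since $D$ is connected, the usual compactness argument gives
\[
\|u-\Pi u\|_{W^{m,p}(D)}\le C\|\nabla^mu\|_{L^p(D)} .
\]
Extend $u-\Pi u$ and add $\Pi u$. If $u=0$ on $B^o$, then $\Pi u=0$.
\end{proof}

Next we define the test functions. Write $\pi(x)=x_1^{m-1}/(m-1)!$, where $x_1$ is the first coordinate of $x$. Suppose that $D$ is Gromov hyperbolic, let $z\in D$, and let $V$ be a union of components of $D\setminus B_z$. Put
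\[
u_{z,V}(x)=\mathbf 1_V(x)\Bigl(1-\chi\Bigl(\frac{x-z}{\Lambda d(z)}\Bigr)\Bigr)\pi(x-z),\qquad x\in D .
\]
The relative boundary of $V$ in $D$ lies in $B_z$, and the second factor vanishes near $B_z$. So $u_{z,V}$ is smooth in $D$ and belongs to $W^{m,p}(D)$. It vanishes outside $V$, and
\begin{equation}\label{eq:test}
|\nabla^mu_{z,V}|\le\frac C{d(z)}\mathbf 1_{3B_z}\quad\text{in }D,
\qquad
\partial_1^{m-1}u_{z,V}=\mathbf 1_V\quad\text{in }D\setminus3B_z .
\end{equation}

\subsection{The John condition}

\begin{prop}\label{prop:john}
If $D$ is Gromov hyperbolic and $p\le n$, then $D$ is a John domain.
\end{prop}

\begin{proof}
For $z\in D$, let $V_z$ be the union of the components of $D\setminus B_z$ that do not contain $o$. We claim that
\begin{equation}\label{eq:volume}
|V_z|\le Cd(z)^n .
\end{equation}
If $B_z$ meets $B^o$, then $d(o)/2\le(1+\Lambda)d(z)$, and \eqref{eq:volume} holds because $|D|<\infty$. So assume that $B_z\cap B^o=\emptyset$. Then $u_{z,V_z}$ vanishes on the component $V'$ of $D\setminus B_z$ that contains $B^o$. Let $U$ be its extension from Lemma \ref{lem:hom}, and put $G=\partial_1^{m-1}U\in W^{1,p}(\IR^n)$. By \eqref{eq:test},
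\[
G=1\ \text{ on }V_z\setminus3B_z,\qquad G=0\ \text{ on }V',\qquad\|\nabla G\|_p\le Cd(z)^{n/p-1}.
\]

If $p<n$, the Sobolev inequality gives $|V_z\setminus3B_z|^{1/p-1/n}\le Cd(z)^{n/p-1}$, and \eqref{eq:volume} follows.

Let $p=n$, let $y\in V_z$, and put $R=\min\{|y-z|,d(o)/2\}$. Since $D$ is connected, the closure of every component of $D\setminus B_z$ meets $B_z$. Hence, for $3\Lambda d(z)<\rho<R$, the sphere $S(z,\rho)$ meets both of the open sets $V_z\setminus3B_z$ and $V'$. Morrey's inequality on the $(n-1)$-dimensional sphere gives
\[
1\le C\rho\int_{S(z,\rho)}|\nabla G|^n
\]
for almost every such $\rho$. Divide by $\rho$ and integrate. Since $\|\nabla G\|_n\le C$, we obtain $R\le Cd(z)$. Thus either $V_z\subset\overline B(z,Cd(z))$ or $d(o)\le2Cd(z)$, and \eqref{eq:volume} holds in both cases.

Now let $\gamma$ be a geodesic from $o$ to a point $x$, and let $z\in\gamma$. Let $z_0=z,z_1,\dots$ be the marks of $\gamma[z,x]$, with $r_j$ and $Q_j$ as in Section \ref{subsec:geod}. Fix $i$, and let $j\ge i$.

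If $Q_j$ meets $B_{z_i}$, then $\frac34r_j\le(1+\Lambda)r_i$, and so $Q_j\subset B(z_i,Cr_i)$. If it does not, then $Q_j\subset V_{z_i}$. This is clear when $o\in B_{z_i}$, and otherwise it follows from ball separation for the geodesic $\gamma[o,z_j]$, which contains $z_i$. The balls $Q_j$ are disjoint, so \eqref{eq:volume} gives
\[
S_i:=\sum_{j\ge i}r_j^n\le C_1r_i^n
\]
with a constant $C_1>1$. Hence $S_{i+1}\le(1-1/C_1)S_i$, and $r_j^n\le C_1(1-1/C_1)^jr_0^n$. By \eqref{eq:marks},
\[
\ell(\gamma[z,x])\le e\sum_jr_j\le Cd(z).\qedhere
\]
\end{proof}

\subsection{The contact codimension}

The next result does not use hyperbolicity.

\begin{prop}\label{prop:contact}
If $D$ is a John domain, then $\kappa(D)>mp$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:A1}, it suffices to prove \eqref{eq:aikawa} with $q=mp$. If $s\ge L$, then $g_s\equiv s$ and there is nothing to prove. Let $s<L$ and $\rho=s/(6A)$. A ball of radius $s$ is covered by a bounded number of balls of radius $\rho/2$. So it is enough to show that, for every $x\in\IR^n$,
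\begin{equation}\label{eq:local}
\int_{B(x,\rho/2)}g_s^{-mp}\le C\rho^{n-mp}.
\end{equation}

Let $\mathcal V$ be the family of components of $D\cap B(x,3\rho)$ that meet $B(x,\rho)$. By Lemma \ref{lem:john}, $\mathcal V$ has at most $(3/a)^n$ members, and each has inner diameter at most $6A\rho=s$. For $V\in\mathcal V$, the function $\mathbf 1_V\,\chi((\cdot-x)/\rho)$ is smooth in $D$, and its $m$-th derivatives are bounded by $C\rho^{-m}$. Let $U_V$ be its extension from Lemma \ref{lem:hom}, and put
\[
H=\sum_{V\in\mathcal V}|\nabla^mU_V|.\qquad\text{Then}\quad\|H\|_p^p\le C\rho^{n-mp}.
\]

Let $z\in B(x,\rho/2)$, and suppose that $g_s(z)<r<\rho/2$. There are $y,y'\in D\cap B(z,r)$ with $\sigma(y,y')>s$. These points lie in $B(x,\rho)$, so they belong to two different members $V$ and $V'$ of $\mathcal V$. By Lemma \ref{lem:john}(1), the balls
\[
W=B(w(y,r),ar),\qquad W'=B(w(y',r),ar)
\]
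lie in $B(z,3r)\subset B(x,2\rho)$, and $W\subset V$, $W'\subset V'$. Therefore $U_V=1$ on $W$ and $U_V=0$ on $W'$.

Let $P$ be given by \eqref{eq:poinc} for $U_V$ on $B(z,3r)$. Then
\[
\avg_W|1-P|+\avg_{W'}|P|\le Cr^mMH(z).
\]
By \eqref{eq:poly}, $\sup_W|P|\le C\avg_{W'}|P|$. It follows that $1\le Cr^mMH(z)$. Letting $r$ decrease to $g_s(z)$, and allowing for the case $g_s(z)\ge\rho/2$, we obtain
\[
g_s^{-m}\le C(\rho^{-m}+MH)\qquad\text{on }B(x,\rho/2).
\]
The maximal theorem now gives \eqref{eq:local}.
\end{proof}

\subsection{The subhyperbolic condition}

In this subsection $D$ is Gromov hyperbolic, $p>n$, and $\alpha=(p-n)/(p-1)$. Note that $0<\alpha<1$ and $(\alpha-1)p+n=\alpha$. Lemma \ref{lem:hom} and Morrey's inequality give, for every smooth $u\in W^{m,p}(D)$,
\begin{equation}\label{eq:morrey}
|\partial_1^{m-1}u(x)-\partial_1^{m-1}u(y)|\le C|x-y|^{1-n/p}\|\nabla^mu\|_{L^p(D)}\qquad(x,y\in D).
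\end{equation}

\begin{lem}\label{lem:sum}
There is $C_2\ge1$ such that, for every geodesic from $x$ to $y$ with marks $z_j$, and every $R\ge|x-y|$,
\[
\sum_{j:\,r_j\le R}r_j^\alpha\le C_2R^\alpha .
\]
\end{lem}

\begin{proof}
Let $J$ be the set of indices $j$ for which neither $x$ nor $y$ lies in $3B_{z_j}$. If $j\notin J$, then $z_j$ is within distance $3\Lambda r_j$ of $x$ or $y$. Since the balls $Q_j$ are disjoint, only a bounded number of indices $j\notin J$ have $r_j$ in a given interval $[2^i,2^{i+1})$. These indices therefore contribute at most $CR^\alpha$.

It remains to estimate the finite sum $S=\sum_{j\in J}r_j^\alpha$. For $j\in J$, let $V_j$ be the component of $D\setminus B_{z_j}$ that contains $y$. By ball separation, $x\notin V_j$. Put
\[
u=\sum_{j\in J}r_j^\alpha\,u_{z_j,V_j}.
\]
By \eqref{eq:test},
\[
\partial_1^{m-1}u(y)-\partial_1^{m-1}u(x)=S,\qquad
|\nabla^mu|\le CF,\quad F:=\sum_{j\in J}r_j^{\alpha-1}\mathbf 1_{3B_{z_j}} .
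\]

The balls $3B_{z_j}$ may overlap heavily, so we estimate $F$ by duality. Let $\varphi\ge0$ with $\|\varphi\|_{p'}=1$. Since $Q_j$ is concentric with $3B_{z_j}$ and has comparable radius,
\[
\int_{3B_{z_j}}\varphi\le C\int_{Q_j}M\varphi .
\]
The balls $Q_j$ are disjoint, so H\"older's inequality and the maximal theorem give
\[
\int F\varphi\le C\Bigl\|\sum_{j\in J}r_j^{\alpha-1}\mathbf 1_{Q_j}\Bigr\|_p\|M\varphi\|_{p'}
\le C\Bigl(\sum_{j\in J}r_j^{(\alpha-1)p+n}\Bigr)^{1/p}=CS^{1/p}.
\]
Thus $\|\nabla^mu\|_p\le CS^{1/p}$. By \eqref{eq:morrey}, $S\le C|x-y|^{1-n/p}S^{1/p}$, that is, $S\le C|x-y|^\alpha$.
\end{proof}

\begin{prop}\label{prop:subhyp}
The domain $D$ is quasiconvex and $\alpha$-subhyperbolic.
\end{prop}

\begin{proof}
Let $x,y\in D$ and $t=|x-y|>0$. For $\rho>t$, let $V$ be the component of $D\cap B(x,3\rho)$ that contains $x$. Suppose that $y\notin V$. The function
\[
u=\mathbf 1_V\,\chi\Bigl(\frac{\cdot-x}\rho\Bigr)\,\pi(\cdot-x)
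\]
is smooth in $D$. It satisfies $\partial_1^{m-1}u(x)=1$, $\partial_1^{m-1}u(y)=0$ and $\|\nabla^mu\|_p\le C\rho^{n/p-1}$. So \eqref{eq:morrey} forces $\rho\le Ct$. Choosing $\rho$ to be a larger fixed multiple of $t$, we find a connected set $V\subset D$ that contains $x$ and $y$ and has diameter at most $T:=6\rho\le Ct$.

We show that $\diam_\sigma V\le CT$. Put $\lambda=eC_2^{1/\alpha}$; we may assume that $\diam_\sigma V>2\lambda T$. Then for every $w\in V$ there is $w'\in V$ with $\sigma(w,w')>\lambda T$. Consider the marks $z_j$ of a geodesic from $w$ to $w'$. Since $|w-w'|\le T$ and $\alpha<1$, Lemma \ref{lem:sum} gives
\[
e\sum_{j:\,r_j\le T}r_j\le e\Bigl(\sum_{j:\,r_j\le T}r_j^\alpha\Bigr)^{1/\alpha}\le\lambda T .
\]
By \eqref{eq:marks}, some mark has $r_j>T$, and the first such mark $w^*$ satisfies $\sigma(w,w^*)\le\lambda T$. Lemma \ref{lem:pack} now gives $\diam_\sigma V\le CT$. Hence $\sigma(x,y)\le Ct$, and $D$ is quasiconvex.

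We turn to the subhyperbolic estimate. If $d(x)\ge2t$, then $d\ge t$ on the segment from $x$ to $y$, and the integral of $d^{\alpha-1}$ over this segment is at most $t^\alpha$.

If $d(x)<2t$, let $\gamma$ be a geodesic from $x$ to $y$. By the Gehring--Hayman inequality, $\ell(\gamma)\le\Lambda\sigma(x,y)\le Ct$. All its marks therefore satisfy $r_j\le d(x)+\ell(\gamma)\le Ct$. By \eqref{eq:marks} and Lemma \ref{lem:sum},
\[
\int_\gamma d(z)^{\alpha-1}\,|dz|\le Ct^\alpha .\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p\le n$. If $D$ is a $W^{m,p}$-extension domain, then it is John by Proposition \ref{prop:john}, and $\kappa(D)>mp$ by Proposition \ref{prop:contact}. Conversely, a Gromov hyperbolic John domain is inner uniform by Theorem \ref{thm:A}, and Theorem \ref{thm:suff} applies when $\kappa(D)>mp$. For $p>n$, the two implications are Proposition \ref{prop:subhyp} and Theorem \ref{thm:subhyp}.
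\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
If $D$ is uniform, then $\kappa(D)=\infty$ by Lemma \ref{lem:qc}, and Theorem \ref{thm:suff} gives (1).

If $D$ is John but not uniform, then it is inner uniform and hence not quasiconvex. So $\kappa(D)\le n$ by Lemma \ref{lem:qc}, and $I_m$ contains no $p>n$ by Proposition \ref{prop:subhyp}. Theorem \ref{thm:main}(1) now gives (2).

If $D$ is not John, then Theorem \ref{thm:main} shows that $I_m$ is contained in $(n,\infty)$ and does not depend on $m$. By Theorem \ref{thm:subhyp}, for every $p\in I_m$ it contains an interval $(\tilde p,\infty)$ with $\tilde p<p$. This gives (3). The remaining assertions follow from (1)--(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bilip}]
Let $f$ be $\lambda$-bi-Lipschitz. It extends to a bi-Lipschitz map between the closures, which takes $\partial D$ onto $\partial D'$. So it changes lengths, inner distances and distances to the boundary by a factor of at most $\lambda$. It follows that $f$ preserves Gromov hyperbolicity, the John condition and $\alpha$-subhyperbolicity. By Theorem \ref{thm:main}, it remains to show that \eqref{eq:kappa} passes from $D$ to $D'$.

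Let $Z'$ denote the contact sets of $D'$. We may assume that $r<s/(3\lambda^2)$. Let $X$ be a maximal $r$-separated subset of $D'\cap Z'(2r,s)\cap B(x,2s)$. Each point of $Z'(r,s)\cap B(x,s)$ is within distance $r$ of this set, and hence within distance $2r$ of $X$. The balls of radius $r/(2\lambda)$ about the points of $f^{-1}(X)$ are disjoint. They lie in $Z(3\lambda r,s/\lambda)$ and in a single ball of radius $5\lambda s$. Therefore
\[
|Z'(r,s)\cap B(x,s)|\le Cr^n\,\#X\le C(r/s)^qs^n .\qedhere
\]
\end{proof}

\subsection{Examples}\label{subsec:examples}

\begin{exam}
Let $F\subset[-1,1]^{n-1}$ be compact and nonempty, and write $x=(x',x_n)$. Put
\[
D=(-4,4)^n\setminus\bigl\{x:\ |x'|_\infty\le3,\ |x_n|\le\min\{1,\dist(x',F)\}\bigr\}.
\]
Then $D$ is the union of the two overlapping Lipschitz domains
\[
D^\pm=\{x\in D:\ \pm x_n>0\ \text{ or }\ |x'|_\infty>3\}.
\]
Two points of $D$ either lie in a common $D^\pm$ or have inner distance at least $2$. Hence $D$ is inner uniform.

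Since $D^+$ and $D^-$ are quasiconvex, for $s<2$ and small $r/s$ the set $Z(r,s)$ contains the $r$-neighborhood of $F\times\{0\}$ and is contained in its $5r$-neighborhood. Thus $\kappa(D)=n-\dim_AF$, where $\dim_A$ is the Assouad dimension. By Corollary \ref{cor:range}, for $1<p<\infty$ the domain $D$ is a $W^{m,p}$-extension domain exactly when
\[
mp<n-\dim_AF .
\]
As $F$ varies, $\kappa(D)$ takes every value in $[1,n]$.
\end{exam}

\begin{rem}
Hyperbolicity is needed for both implications of Theorem \ref{thm:main}(1).

Removing from a ball a set of points that accumulates only at the boundary does not change its Sobolev spaces. The resulting extension domain fails to be John if the points become dense enough near the boundary.

In the other direction, let $1<p\le n$. Points have zero $p$-capacity, so there is $\varphi\in W^{1,p}(\IR^n)$ of arbitrarily small norm that equals $1$ on an open set $G$ containing a dense subset of the hyperplane $\{x_n=0\}$. Let $D$ be the unit ball with $\{x_n=0\}\setminus G$ removed. This domain is John and quasiconvex, so $\kappa(D)=\infty$. The function $(1-\varphi)\operatorname{sign}x_n$ belongs to $W^{1,p}(D)$. If the norm of $\varphi$ is small, it has different traces on the two sides of the hyperplane, and so it has no extension.
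\end{rem}

\end{document}
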